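# Stark resonances fill a sector: a weak-field Weyl law in dimensions $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herbst and Rama showed, in two one-dimensional models, that pre-existing resonances are unstable under a weak constant electric field $f$. We treat $-\Delta+V+fx_1$ on $\mathbb R^d$, $d\ge 2$, with $V$ real, bounded and compactly supported. For every $V$, the continued resolvent diverges as $f\downarrow0$ at every point of the sector $-2\pi/3<\arg z<0$. For almost every $V$, the resonances fill this sector. Their number is of order $f^{-d}(\log\frac1f)^{1-d}$, with an explicit density independent of $V$. Thus pre-existing resonances are unstable in higher dimensions too, but the resonance-free region behind the one-dimensional theorems disappears.

## 1. Introduction

Let $H_f=-\Delta+V+fx_1$ on $L^2(\mathbb R^d)$, with $V$ real, bounded and compactly supported. Let $B=\{|x|<b\}$ contain the support of $V$. For $f\ge 0$, the operator $1_B(H_f-z)^{-1}1_B$ continues meromorphically from $\operatorname{Im}z>0$, across $(0,\infty)$, to the lower half-plane $\mathbb C_-$. Call the continuation $R_f(z)$. Its poles in $\mathbb C_-$ are the *resonances*, and those for $f=0$ are called *pre-existing*. Put
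$$\Sigma=\{z:-2\pi/3<\arg z<0\}.$$

### Previous results

Herbst and Rama [HR] studied a Friedrichs model and a rank-one perturbation in $d=1$. In bounded regions of $\Sigma$ where a product of form factors stays away from zero, they proved that all resonances satisfy $|\operatorname{Im}z|\le c_0f$. Hence none converges to a pre-existing resonance, and analytic continuation does not commute with $f\downarrow0$. They conjectured a similar instability for more realistic models. Herbst and Mavi [HM] treated two delta potentials, and Jensen and Yajima [JY] a class of finite-rank perturbations, again in $d=1$.

The strongest result I know is due to Froese and Herbst [FH]. For $d=1$ and bounded compactly supported $V$, the resonances crowd along the two rays bounding $\Sigma$. Inside $\Sigma$ they can accumulate only at zeros of a continued reflection coefficient. Froese and Herbst describe their results in higher dimensions as "only a start on the problem". I know of no earlier determination of the number or distribution of the resonances in $\Sigma$ for $d\ge2$.

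### New results

From now on $d\ge2$. Let $\mu_f$ be the counting measure of the resonances, with multiplicity. With $dA$ denoting area, put
$$N_f=\frac1{f^{d}(\log\frac1f)^{d-1}},\qquad d\mu=\frac{2|z|}{\pi\,(d-2)!}\Big(\frac23\,|\operatorname{Im}z^{3/2}|\Big)^{d-2}1_\Sigma(z)\,dA(z).$$

"Almost every potential" has the following meaning. Fix an open cube $\mathcal Q$, however small, and a real $\chi\in C_c^\infty(\mathcal Q)$ equal to $1$ on some ball $\omega$. Let $(e_n)_{n\geq1}$ be the real trigonometric orthonormal basis of $L^2(\mathcal Q)$, ordered by frequency. Let the $\xi_n$ be independent and uniform on $[-1,1]$, and set
$$v_\xi=\chi\sum_n a_n\xi_ne_n,\qquad a_n>0,\quad \sum a_n<\infty,\quad \log\frac1{a_n}=o(\log n\,\log\log n).\tag{1.1}$$
For example, $a_n=\varepsilon n^{-\sqrt{\log\log(n+16)}}$ gives an arbitrarily small perturbation in $C_c^\infty(\mathcal Q)$.

**Theorem 1 (Weyl law).** *Let $V_0$ be any real, bounded, compactly supported function, and let $V=V_0+v_\xi$. Almost surely,*
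$$\lim_{f\downarrow0}\frac{\mu_f(K)}{N_f}=\mu(K)\tag{1.2}$$
*for every compact $K\subset\mathbb C_-$ whose boundary has area zero.*

The potential is real and independent of $f$, and no values of $f$ are excluded from the limit. For $d=3$ the density is $\frac4{3\pi}|z|\,|\operatorname{Im}z^{3/2}|$.

**Theorem 2 (every potential).** *Let $V$ be real, bounded and compactly supported.*

*(a) For compact $K\subset\mathbb C_-$ we have $\mu_f(K)=O(N_f)$. If $K\cap\overline\Sigma=\emptyset$, then $\mu_f(K)=0$ for small $f$.*

*(b) $\|R_f(z)\|\to\infty$ as $f\downarrow0$, uniformly on compact subsets of $\Sigma$. At a pole the norm is taken to be $\infty$.*

The second sentence of (a) is elementary, and I claim no novelty for it. Part (b) extends the non-commutation found in [HR] to all $d\ge2$, with no non-vanishing hypothesis.

Call a pre-existing resonance $r_0$ of multiplicity $m$ *stable* if every sufficiently small disc about $r_0$ contains exactly $m$ resonances of $H_f$ for small $f$. Theorems 1 and 2(a) give the following at once.

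**Corollary.** *For $V=V_0+v_\xi$, almost surely no pre-existing resonance $r_0$ is stable. The number of resonances of $H_f$ in a small disc about $r_0$ tends to $\infty$ if $r_0\in\overline\Sigma$, and is eventually $0$ otherwise. Moreover, every point of $\Sigma$ is a limit of resonances of $H_f$ as $f\downarrow0$.*

So the instability conjectured in [HR] holds for almost every one-body operator of this class. However, the literal analogue of the theorems of [HR, JY], that no resonance approaches $r_0\in\Sigma$, is false for $d\ge2$.

Some restriction on $V$ is needed in Theorem 1, since $V=0$ has no resonances. I do not know whether (1.2) holds for every $V\ne0$. Coulomb tails and many-body systems are not treated.

### Method

As in [HR, FH], the continued free resolvent is the true resolvent plus a continued spectral density. That density has rank one for $d=1$ and infinite rank for $d\ge2$. Sections 2 and 3 determine its singular values. Section 4 reduces (1.2) to the bound $\|R_f(z)\|\le e^{o(1/f)}$, which Sections 5–7 prove almost surely.

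Several ideas have precedents.

- Spreading a lower bound by subharmonicity is familiar from work on generic resonance counting without a field [CH, DV].
- Random perturbations and complex symmetry were used to obtain Weyl laws by Sjöstrand [Sj1, Sj2], following Hager.
- Real random matrices with a non-real shift obey an improved tail bound for the least singular value; see [BGKS]. Proposition 11 is an analogue for Schrödinger operators. It is what lets us control all $f$ simultaneously.

### Notation and standard facts

Throughout, $f>0$ is small and
$$\Lambda=\log\frac1f,\qquad \ell=\frac1{f\Lambda},\qquad\text{so that}\quad N_f=\frac{\ell^{d-1}}f=\Lambda\ell^d,\quad \log\ell\sim\Lambda .$$
A factor $e^{C\ell}$ absorbs powers of $1/f$ and is $e^{o(1/f)}$. Constants are independent of $f$, locally uniform in $z$, and uniform for $V$ in bounded subsets of $L^\infty(B)$. We write $(u,w)=\int uw$ for the bilinear pairing, $X^T$ for the corresponding transpose, and $s_1(X)\ge s_2(X)\ge\dots$ for singular values.

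Using the principal branch, set
$$\Phi(z)=-\tfrac43\operatorname{Re}(-z)^{3/2},\qquad U=\frac{2^{2-d}}{d!}\max(\Phi,0)^d .$$
The function $\Phi$ is harmonic on $\mathbb C\setminus[0,\infty)$, with $|\nabla\Phi|^2=4|z|$. On $\mathbb C_-$ it equals $-\frac43\operatorname{Im}z^{3/2}$ and is positive exactly on $\Sigma$. Hence $\mu=\frac1{2\pi}\Delta U$ on $\mathbb C_-$.

We use interior elliptic regularity and the following facts.

**(F1)** (Weyl and Horn; see [Si].) We have $|\det(1+X)|\le\prod_j(1+s_j(X))$ and $\prod_{j\le m}s_j(XY)\le\prod_{j\le m}s_j(X)s_j(Y)$. Consequently $\prod_j(1+cs_j(XY))\le\prod_j(1+cs_j(X)s_j(Y))$ for $c>0$.

**(F2)** [Hö, Theorem 4.1.9] Let $w_n$ be subharmonic and locally uniformly bounded above on a connected open set. Either $w_n\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $w$. Along such a subsequence, $\limsup w_n\le w$ everywhere.

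**(F3)** (Propagation of smallness [ARRV, §5].) Let $\Omega$ be bounded, open and connected, let $\Omega'\Subset\Omega$, and let $\omega'\Subset\Omega$ be a ball. If $(-\Delta+q-z)w=0$ in $\Omega$ with $q$ real and bounded, then
$$\|w\|_{L^2(\Omega')}\le C\|w\|_{L^2(\omega')}^\theta\|w\|_{L^2(\Omega)}^{1-\theta}.$$
Here $C$ and $\theta\in(0,1)$ depend only on the sets and on bounds for $\|q\|_\infty$ and $|z|$. (To reduce to real coefficients, apply the cited result to the real and imaginary parts of $w(x)e^{t\sqrt z}$ in $d+1$ variables.)

**(F4)** For polynomials of degree $\le n$ in a fixed number of variables, the Euclidean norm $|p|$ of the coefficients and the $L^2$ or sup norms on fixed real or complex balls are all comparable, within factors $C^{n+1}$.

## 2. The determinant and its upper bound

Write $x=(x_1,x')$. For $\eta\in\mathbb R^{d-1}$ and $z\in\mathbb C$, put
$$A_z(x_1,\eta)=(2\pi)^{\frac{1-d}2}f^{-\frac16}\operatorname{Ai}\big(f^{-\frac23}(fx_1+|\eta|^2-z)\big),\qquad \Gamma_zh(x)=\int e^{i\eta\cdot x'}A_z(x_1,\eta)h(\eta)\,d\eta .$$
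For $h\in L^2(\mathbb R^{d-1})$, the function $\Gamma_zh$ is an entire solution of
$$(-\Delta+fx_1-z)u=0.\tag{2.1}$$
We regard $\Gamma_z$ as an operator into $L^2(B)$. It is Hilbert–Schmidt and entire in $z$. Let $Jh(\eta)=h(-\eta)$ and $E_z=\Gamma_zJ\Gamma_z^T$.

The Fourier transform in $x'$ and the Airy transform in $x_1$ diagonalize $-\Delta+fx_1$. They show that, for real $z$, the operator $E_z=\Gamma_z\Gamma_z^*$ is its spectral density, cut off to $B$. So the cut-off free resolvent continues from $\operatorname{Im}z>0$ to an entire compact family $G=G^T$. On $\mathbb C_-$,
$$G=G_-+\mathcal E,\qquad G_-=(-\Delta+fx_1-z)^{-1},\qquad \mathcal E=2\pi iE_z .\tag{2.2}$$
Operators act on $L^2(B)$ unless stated otherwise. Formula (2.2) also defines $G\psi$ on all of $\mathbb R^d$ for $\psi\in L^2(B)$.

For $z\in\mathbb C_-$, the symbol $(H_f-z)^{-1}$ always means the true resolvent, whose norm is at most $1/|\operatorname{Im}z|$. Thus
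$$Z=(1+VG_-)^{-1}=1-V(H_f-z)^{-1}$$
and $Z^{-1}$ are bounded uniformly in $f$. With $R=R_f(z)$ and $L=1+ZV\mathcal E$, we have
$$1+VG=Z^{-1}L,\qquad R=G(1+VG)^{-1}=GL^{-1}Z=R^T,\qquad (1+VG)^{-1}=1-VR.\tag{2.3}$$
The resonances are therefore the zeros of the holomorphic function $D_f(z)=\det L$. Multiplicity means the order of the zero, so $\mu_f=\frac1{2\pi}\Delta\log|D_f|$. Set
$$\rho=\rho(f,z,V)=1+\|R\|\in[1,\infty].$$

**Lemma 3.** *For $z$ in a compact subset of $\mathbb C$ and $x\in\mathbb C^d$ with $|x|\le1/f$,*
$$|\Gamma_zh(x)|\le Cf^{-1/6}e^{\Phi(z)/(2f)+C|x|}\|h\|.$$

*Proof.* Let $a(w)=\frac23\operatorname{Re}w^{3/2}$, so that $\Phi(z)=-2a(-z)$. The Airy asymptotics give $|\operatorname{Ai}(w)|\le Ce^{-a(w)}$ on $\mathbb C$. The function $a$ is continuous and nondecreasing in $\operatorname{Re}w$, and $|\nabla a|=|w|^{1/2}$ off the cut. Hence
$$|e^{i\eta\cdot x'}A_z(x_1,\eta)|\le Cf^{-1/6}\exp\Big(\frac{\Phi(z)}{2f}-\frac{\delta(\eta)}f+C(1+|\eta|)|x|\Big),$$
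where $\delta(\eta)=a(|\eta|^2-z)-a(-z)\ge0$. For large $|\eta|$ we have $\delta(\eta)\ge|\eta|^3/3$, and then $\delta(\eta)/f$ dominates the last term because $|x|\le1/f$. Apply Cauchy–Schwarz. ∎

For a solution $u$ of (2.1), let
$$\mathcal J_ku=\big(\partial_{x'}^\alpha u(0),\ \partial_1\partial_{x'}^\alpha u(0)\big)_{|\alpha|\le k}\in\mathbb C^{m_k},\qquad m_k=2\binom{k+d-1}{d-1}.$$
Put $m_{-1}=0$. For $j\ge1$, let $k(j)$ be the integer $k\geq0$ with $m_{k-1}<j\le m_k$. The value $k$ is taken $m_k-m_{k-1}\sim2k^{d-2}/(d-2)!$ times.

**Lemma 4.** *For $z$ in a compact subset of $\mathbb C$ and all $j$,*
$$s_j(\Gamma_z)\le\exp\Big(\frac{\Phi(z)}{2f}+C\ell-k(j)\log\frac\ell b\Big).$$

*Proof.* Let $k=k(j)$ and $u=\Gamma_zh$. The condition $\mathcal J_{k-1}u=0$, which is empty if $k=0$, has codimension at most $m_{k-1}<j$. By (2.1) and induction on the number of $x_1$-derivatives, it forces all derivatives of $u$ of order less than $k$ to vanish at $0$. The Schwarz lemma on complex lines then gives
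$$\sup_B|u|\le(b/\ell)^k\sup_{x\in\mathbb C^d,\,|x|\le\ell}|u|.$$
Use Lemma 3 and the min–max principle. ∎

In particular, since $s_j(\mathcal E)\le2\pi\|\Gamma_z\|s_j(\Gamma_z)$,
$$s_j(\mathcal E)\le\exp\big(C/f-k(j)\Lambda/2\big).\tag{2.4}$$

By (F1), $\log|D_f|\le\sum_j\log(1+Cs_j(\Gamma_z)^2)$. For $C'$ large, the terms with $k(j)>C'\ell$ sum to $O(1)$. A term with $k(j)=t\ell\le C'\ell$ is at most $f^{-1}((\Phi-2t)_++o(1))$. Passing to the Riemann integral, we get, locally uniformly on $\mathbb C_-$,
$$\frac{\log|D_f|}{N_f}\le\frac2{(d-2)!}\int_0^\infty t^{d-2}(\Phi-2t)_+\,dt+o(1)=U+o(1).\tag{2.5}$$

**Proof of Theorem 2(a).** On compact subsets of $\mathbb C_-\setminus\overline\Sigma$ we have $\Phi\le-c<0$. There Lemma 4 shows that $\mathcal E\to0$ in trace norm, so $D_f\to1$. This proves the second assertion. Together with (2.5) and (F2), it also shows that $N_f^{-1}\log|D_f|$ stays bounded in $L^1_{\rm loc}(\mathbb C_-)$. Taking Laplacians gives the first assertion. ∎

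## 3. Lower bounds for the singular values

We first show that Lemma 4 is essentially sharp at $z=-1$. Put
$$\kappa(s)=f^{1/3}\frac{\operatorname{Ai}'}{\operatorname{Ai}}\big(f^{-2/3}(1+s)\big),\qquad\text{so that}\quad\partial_1A_{-1}(0,\eta)=\kappa(|\eta|^2)A_{-1}(0,\eta).$$
By the Airy asymptotics, $\kappa$ is holomorphic and uniformly bounded on $|s|\le\frac12$.

**Lemma 5.** *Let $0<r<\frac14$ and $n\le1/(10f)$. For all polynomials $p,q$ on $\mathbb R^{d-1}$ of degree at most $n$,*
$$|p|+|q|\le C_r^{\,n+1}f^{-C_r}\,\big\|p+\kappa(|\eta|^2)q\big\|_{L^2(|\eta|<r)} .$$

*Proof.* We start in one variable, with the positivity argument from Padé approximation of Markov functions. The function $\operatorname{Ai}$ has order $3/2$, and its zeros are simple and negative. Hadamard's factorization therefore gives
$$\kappa(s)=\kappa(0)+f\sum_i\Big(\frac1{s-\sigma_i}+\frac1{\sigma_i}\Big),\qquad\sigma_i<-1 .$$
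Let $P,Q$ be polynomials in $s$ of degree at most $n$. Put $g=P+\kappa Q$ and $Q^*(s)=\overline{Q(\bar s)}$. The function $QQ^*/(s-\sigma_i)$ differs from $|Q(\sigma_i)|^2/(s-\sigma_i)$ by a polynomial of degree less than $2n$. So the Taylor coefficient of $s^{2n+1}$ in $gQ^*$ is $-f\sum_i|Q(\sigma_i)|^2\sigma_i^{-2n-2}$. Cauchy's estimate gives
$$f\sum_i|Q(\sigma_i)|^2|\sigma_i|^{-2n-2}\le C^{n+1}|Q|\sup_{|s|=1/4}|g|.\tag{3.1}$$

By Sturm comparison, every closed interval of length $\pi f$ in $[-3,-2]$ contains some $\sigma_i$. Divide $[-3,-2]$ into $2(n+1)$ equal intervals and choose a pole in every second one. The $i$-th and $j$-th chosen poles are at least $|i-j|/(2n+2)$ apart. Lagrange interpolation at these poles gives $|Q|\le C^{n+1}\max|Q(\sigma_i)|$, the maximum being over the chosen poles. So the left side of (3.1) is at least $fC^{-n-1}|Q|^2$. Using also $P=g-\kappa Q$, we obtain
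$$|P|+|Q|\le f^{-1}C^{n+1}\sup_{|s|=1/4}|g|.\tag{3.2}$$

Now normalize $|p|+|q|=1$ and let $h(\eta)=p(\eta)+\kappa(\eta\cdot\eta)q(\eta)$. This function is holomorphic and bounded by $C^{n+1}$ in the complex ball $|\eta|<0.7$. For a real unit vector $\vartheta$, write $h(t\vartheta)=g_0(t^2)+tg_1(t^2)$. Both $g_0$ and $g_1$ have the form $P+\kappa Q$. Thus (3.2) bounds $p$ and $q$ on the real unit ball, and (F4) gives
$$1\le f^{-1}C^{n+1}\sup_{\vartheta}\ \sup_{t\in\mathbb C,\ |t|=1/2}|h(t\vartheta)|.$$
Apply the two-constants theorem in $\{|t|<0.7\}\setminus[-r/2,r/2]$. It yields a real point $\eta_0$ with $|\eta_0|\le r/2$ and $|h(\eta_0)|\ge C_r^{-n-1}f^{C_r}$. Since $|\nabla h|\le C^{n+1}$ on $|\eta|<r$, the $L^2$ norm has a lower bound of the same form. ∎

**Lemma 6.** *For fixed $t>0$, uniformly in $0\le k\le t\ell$,*
$$\log s_{m_k}(\Gamma_{-1})\ge\frac{\Phi(-1)}{2f}-k\Lambda-o(1/f).$$

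*Proof.* Derivatives in $x'$ preserve (2.1). Applying the interior gradient estimate on $k$ nested balls gives, for solutions in $B$,
$$|\mathcal J_ku|\le(C(k+1))^{k+C}\|u\|_{L^2(B)}\le e^{k\Lambda+o(1/f)}\|u\|_{L^2(B)}.$$
Hence $s_{m_k}(\mathcal J_k\Gamma_{-1})\le e^{k\Lambda+o(1/f)}s_{m_k}(\Gamma_{-1})$.

The transpose of $\mathcal J_k\Gamma_{-1}$ sends $c\in\mathbb C^{m_k}$ to $A_{-1}(0,\eta)\,(p+\kappa(|\eta|^2)q)$. Here $p,q$ have degree at most $k$ and $|p|^2+|q|^2=|c|^2$. On $|\eta|<r$ we have $A_{-1}(0,\eta)\ge C^{-1}\exp(-\frac2{3f}(1+r^2)^{3/2})$. By Lemma 5,
$$\log s_{m_k}(\mathcal J_k\Gamma_{-1})\ge-\frac2{3f}(1+r^2)^{3/2}-C_{r,t}\,\ell .$$
Since $\Phi(-1)=-\frac43$ and $r$ is arbitrarily small, the lemma follows. ∎

**Proposition 7.** *For $\varepsilon>0$ and compact $K\subset\mathbb C_-$, the set of $z\in K$ with*
$$\log\det(1+|\mathcal E|)<(U(z)-\varepsilon)N_f$$
*has area tending to $0$ as $f\downarrow0$.*

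*Proof.* Fix $t>0$. Let $m=m_{\lfloor t\ell\rfloor}$ and $\gamma=4/(d\,(d-2)!)$. Then
$$\frac mf\sim\frac{2t^{d-1}}{(d-1)!}N_f,\qquad 2\Lambda\sum_{j\le m}k(j)\sim\gamma t^dN_f .$$
The function
$$w_f(z)=N_f^{-1}\big(\log\|{\textstyle\bigwedge^m}E_z\|-m\Phi(z)/f\big)$$
is subharmonic on the connected set $\mathbb C\setminus[0,\infty)$. By (F1) and Lemma 4, $w_f\le-\gamma t^d+o(1)$ locally uniformly. At $z=-1$ we have $s_j(E_z)=s_j(\Gamma_z)^2$, so Lemma 6 gives $w_f(-1)\to-\gamma t^d$.

By (F2), every sequence $f\to0$ has a subsequence along which $w_f$ converges in $L^1_{\rm loc}$ to a subharmonic $w\le-\gamma t^d$ with $w(-1)=-\gamma t^d$. By the maximum principle, $w$ is constant. Hence $w_f\to-\gamma t^d$ in $L^1_{\rm loc}$.

Since $\det(1+|\mathcal E|)\ge\|\bigwedge^mE_z\|$, it follows that
$$N_f^{-1}\log\det(1+|\mathcal E|)\ge\frac{2t^{d-1}}{(d-1)!}\Phi-\gamma t^d-o(1),$$
where the error tends to $0$ in measure on $K$. The supremum over $t>0$ of the main term is $U$; it is attained at $t=\Phi/2$ when $\Phi>0$. Finitely many values of $t$ approximate this supremum uniformly on $K$. ∎

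## 4. A resolvent bound implies the Weyl law

**Proposition 8.** *If $f\log\rho(f,z,V)\to0$ as $f\downarrow0$ for almost every $z\in\mathbb C_-$, then $V$ satisfies (1.2).*

*Proof.* Fix such a $z$. By (2.2) and (2.3),
$$L^{-1}=(1-VR)Z^{-1},\qquad \mathcal EL^{-1}=RZ^{-1}-G_-L^{-1}.$$
Both operators have norm at most $C\rho$. Using the polar decomposition $\mathcal E=\mathcal U|\mathcal E|$, write
$$(1+|\mathcal E|)L^{-1}=1+X,\qquad X=(1-ZV\mathcal U)\,|\mathcal E|\,L^{-1}.$$
Then $s_j(X)\le C\rho\min(1,s_j(\mathcal E))$. For small $f$ we have $\rho\le e^{1/f}$. So by (2.4), the $s_j(X)$ with $k(j)>C'\ell$ have bounded sum when $C'$ is large. There are $O(\ell^{d-1})$ other indices. By (F1),
$$\log\det(1+|\mathcal E|)-\log|D_f|=\log|\det(1+X)|\le C\ell^{d-1}\log(C\rho)=o(N_f).$$
Together with Proposition 7 and (2.5), this shows that $N_f^{-1}\log|D_f|\to U$ locally in measure on $\mathbb C_-$. By (F2), the convergence holds in $L^1_{\rm loc}$. Taking Laplacians, $N_f^{-1}\mu_f\to\mu$ vaguely. Since $\mu$ is absolutely continuous, (1.2) follows. ∎

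## 5. Two deterministic estimates

Let $z\in\mathbb C_-$. If $\rho<\infty$ and $\psi\in L^2(B)$, then $R\psi=G(1-VR)\psi$ is defined on $\mathbb R^d$ and solves $(H_f-z)R\psi=\psi$ there.

**Lemma 9.** *(a) We have $\|R\psi\|_{L^2(3B)}+\|R\psi\|_{H^1(B)}\le e^{C\ell}\rho\|\psi\|$.*

*(b) The function $1/\rho$ is continuous in $(f,z,V)$. It is locally Lipschitz in $f$, with $|\partial_f(1/\rho)|\le e^{C\ell}$.*

*Proof.* (a) Let $\|\psi\|=1$ and $w=\mathcal E(1-VR)\psi$. Then $\|R\psi-w\|_{L^2(\mathbb R^d)}\le C\rho$, and so $\|w\|_{L^2(B)}\le C\rho$. By Lemma 3, $|w|\le e^{C/f}\rho$ on the complex ball of radius $1/f$.

Let $P$ be the Taylor polynomial of $w$ of degree $n=\lceil C'\ell\rceil$. If $C'$ is large, then on $3B$
$$|w-P|\le e^{C/f}\rho\,(3bf)^n\le\rho .$$
By (F4), $\|P\|_{L^2(3B)}\le C^{n+1}\|P\|_{L^2(B)}\le e^{C\ell}\rho$. This proves the $L^2$ bound. Interior regularity gives the $H^1$ bound.

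(b) The dilation $u(x)\mapsto\lambda^{d/2}u(\lambda x)$ intertwines $\lambda^2(-\Delta+fx_1-z)$ with $-\Delta+\lambda^3fx_1-\lambda^2z$. Translation by $a$ in $x_1$ replaces $z$ by $z+fa$. The resulting identities for matrix elements of $G$ between $C_c^\infty$ functions continue from $\operatorname{Im}z>0$ to all $z$. Differentiating them at $\lambda=1$ and $a=0$ gives, weakly,
$$(3f\partial_f+2z\partial_z)G=[x\cdot\nabla,G]-2G,\qquad f\partial_zG=-[\partial_1,G].$$
Eliminating $\partial_zG$, we find
$$\partial_fG=YG+(YG)^T,\qquad Y=\frac1{3f}\Big(x\cdot\nabla+\frac{d-2}2+\frac{2z}f\,\partial_1\Big).\tag{5.1}$$
By (2.2) and interior regularity, $G:L^2(B)\to H^2(B)$ is bounded locally uniformly in $f>0$. So (5.1) makes $G$ locally Lipschitz in $f$ in operator norm. By interpolation $YG$ is norm continuous, and (5.1) holds in norm.

Where $\rho<\infty$, (2.3) now gives
$$\partial_fR=(1-RV)(\partial_fG)(1-VR)=(1-RV)YR+\big((1-RV)YR\big)^T .$$
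By (a), $\|\partial_fR\|\le e^{C\ell}\rho^2$. This is the claimed bound on the open set $\{\rho<\infty\}$. Since $\|(1+VG)^{-1}\|\le C\rho$, the function $1/\rho$ tends to $0$ at every point where $1+VG$ is not invertible. Continuity and the Lipschitz bound therefore extend across those points. ∎

## 6. A tail bound with exponent greater than one

Now let $V=V_0+v_\xi$, and take $B\supset\overline{\mathcal Q}$. These potentials are uniformly bounded. Fix $z\in\mathbb C_-$. Let $(\psi_j)$ be a real orthonormal basis of Neumann eigenfunctions of $B$, ordered by eigenvalue.

Put $F_j(\xi)=(\psi_j,R\psi_j)$. The resolvent identity and $R^T=R$ give
$$\frac{\partial F_j}{\partial\xi_n}=-a_nc_{jn},\qquad c_{jn}=\int\chi e_n\,(R\psi_j)^2dx .\tag{6.1}$$
The next lemma says that when $\rho$ is large, two of the real variables $\xi_n$ move some $F_j$ in independent directions of the complex plane.

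**Lemma 10.** *There is a constant $C_0$ such that, with $n_0=e^{C_0\ell}$, the following holds for small $f$ and all $\xi$. If $n_0\le\rho<\infty$, then there are $j,n,n'\le n_0$ with*
$$|\operatorname{Im}(\overline{c_{jn}}\,c_{jn'})|\ge\rho^4/n_0 .$$

*Proof.* The constants $C$ below do not depend on $C_0$, which is chosen last.

*Step 1: a normalized solution.* Let $\Pi_M$ be the orthogonal projection onto the span of $\psi_1,\dots,\psi_M$. We have $\|(1-\Pi_M)u\|\le CM^{-1/d}\|u\|_{H^1(B)}$. By Lemma 9(a), some $M\le e^{C\ell}$ satisfies $\|(1-\Pi_M)R\|\le\rho/4$. Transposing gives $\|R(1-\Pi_M)\|\le\rho/4$, so $\|R\Pi_M\|\ge\rho/2$. Hence some $j\le M$ has $\|R\psi_j\|_{L^2(B)}\ge\rho/(2\sqrt M)$.

The function
$$w=\rho^{-1}\big(R\psi_j-(H_f-z)^{-1}\psi_j\big)$$
solves $(H_f-z)w=0$. For $C_0$ large, it satisfies $\|w\|_{L^2(B)}\ge e^{-C\ell}$ and $\|w\|_{L^2(3B)}\le e^{C\ell}$. Fix a ball $\omega'\Subset\omega$. Elliptic regularity and (F3) give
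$$\|w\|_{C^{1,1/2}(\overline{\mathcal Q})}\le e^{C\ell},\qquad\|w\|_{L^2(\omega')}\ge e^{-C\ell}.\tag{6.2}$$

*Step 2: the phase of $w$ varies.* Since $V$ is real,
$$\operatorname{div}\operatorname{Im}(\bar w\nabla w)=|\operatorname{Im}z|\,|w|^2 .$$
Test this against a nonnegative function in $C_c^\infty(\omega)$ equal to $1$ on $\omega'$. By (6.2), there is $x_0\in\omega$ with $|\operatorname{Im}(\bar w\nabla w)(x_0)|\ge e^{-C\ell}$. Since $|\nabla w|\le e^{C\ell}$, we also have $|w(x_0)|\ge e^{-C\ell}$.

*Step 3: Fourier coefficients.* Let $h=\chi w^2$ and $g(x,y)=\operatorname{Im}(\overline{h(x)}h(y))$. Then $g$ is compactly supported in $\mathcal Q\times\mathcal Q$, its $C^{1,1/2}$ norm is at most $e^{C\ell}$, and
$$|\nabla_yg(x_0,x_0)|=2|w(x_0)|^2\,|\operatorname{Im}(\bar w\nabla w)(x_0)|\ge e^{-C\ell}.$$
So one directional derivative of $g$ is at least $e^{-C\ell}$ on a ball of radius $e^{-C\ell}$. It follows that $\|g\|_{L^2}\ge e^{-C\ell}$.

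The Fourier coefficients of $g$ are $g_{nn'}=\operatorname{Im}(\overline{h_n}h_{n'})$, where $h_n=\int he_n$. They satisfy
$$\sum_{\max(n,n')>M'}g_{nn'}^2\le C(M')^{-2/d}\|g\|_{H^1}^2 .$$
For some $M'\le e^{C\ell}$, this is at most $\frac12\|g\|_{L^2}^2$. Hence there are $n,n'\le M'$ with $|g_{nn'}|\ge e^{-C\ell}$.

Finally, $c_{jn}=\rho^2h_n+O(e^{C\ell}\rho)$, so
$$\operatorname{Im}(\overline{c_{jn}}c_{jn'})=\rho^4g_{nn'}+O(e^{C\ell}\rho^3).$$
Taking $C_0$ large finishes the proof. ∎

**Proposition 11.** *For fixed $z\in\mathbb C_-$, uniformly in $\tau\ge1$,*
$$\mathbb P(\tau\le\rho<\infty)\le e^{o(1/f)}\,\tau^{-3/2}.$$

*Proof.* The bound is trivial for $\tau<n_0$. By dyadic summation it suffices to bound $\mathbb P(\tau\le\rho\le2\tau)$ for $\tau\ge n_0$. Put
$$\beta=n_0^{-1}\min_{n\le n_0}a_n^2 .$$
By (1.1) and $\ell\log\ell\sim1/f$, we have $\beta=e^{-o(1/f)}$.

Fix $j,n,n'\le n_0$ with $n\ne n'$. Freeze all coordinates of $\xi$ except $\zeta=(\xi_n,\xi_{n'})$. Regard $F=F_j$ as a map from the $\zeta$-plane to $\mathbb C=\mathbb R^2$, and let
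$$S=\{\zeta\in[-1,1]^2:\ \tau\le\rho\le2\tau,\ \ |\operatorname{Jac}F|\ge\beta\tau^4\}.$$
By (6.1), $\operatorname{Jac}F=a_na_{n'}\operatorname{Im}(\overline{c_{jn}}c_{jn'})$. By Lemma 10, every $\xi$ with $\tau\le\rho\le2\tau$ has $\zeta\in S$ for at least one of the at most $n_0^3=e^{o(1/f)}$ triples. By Fubini, it is enough to prove, uniformly in the frozen coordinates,
$$|S|\le e^{o(1/f)}\tau^{-3/2}.\tag{6.3}$$

*Rational approximation.* Let $p=\lceil C_1(1/f+\log\tau)\rceil$ with $C_1$ large. The operator $Z$ is holomorphic and uniformly bounded for $\zeta$ in a fixed complex neighbourhood of $[-1,1]^2$. Divide the square into $O(1)$ small squares, and replace $S$ by its intersection with one of them. On a fixed complex neighbourhood of that square, the Taylor polynomial $\tilde Z$ of degree $p$ satisfies $\|Z-\tilde Z\|\le C2^{-p}$.

By (2.4), there is an operator $\tilde{\mathcal E}$, independent of $\zeta$ and of rank $r\le m_p$, with $\|\mathcal E-\tilde{\mathcal E}\|\le e^{C/f}2^{-p}$. In analogy with (2.3), define
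$$\tilde F=\big(\psi_j,\ G(1+\tilde ZV\tilde{\mathcal E})^{-1}\tilde Z\psi_j\big).$$
Factor $\tilde{\mathcal E}=X_1X_2$ through $\mathbb C^r$. Then
$$(1+\tilde ZV\tilde{\mathcal E})^{-1}=1-\tilde ZVX_1(1+X_2\tilde ZVX_1)^{-1}X_2 .$$
By Cramer's rule, $\tilde F=P_1/P_2$ with $P_2=\det(1+X_2\tilde ZVX_1)$. Here $P_1$ and $P_2$ are polynomials in $\zeta$ of degree at most $(r+2)(p+1)\le Cp^d$.

At complex points within $c/\tau$ of $S$, a Neumann series gives $\|R\|\le4\tau$, and hence $\|L^{-1}\|\le C\tau$. If $C_1$ is large, then at these points $P_2\ne0$ and
$$|F-\tilde F|\le e^{C/f}\tau^22^{-p}\le e^{-1/f}/\tau .$$
Cauchy's estimate gives $|\nabla(F-\tilde F)|\le Ce^{-1/f}$ on $S$. Also $|F|\le2\tau$ and $|\nabla F|\le C\tau^2$ on $S$. Therefore, on $S$,
$$|\tilde F|\le3\tau,\qquad|\operatorname{Jac}\tilde F|\ge\tfrac12\beta\tau^4 .$$

*Counting.* Given $y\in\mathbb C$, each point of $S$ with $\tilde F=y$ is a nondegenerate solution of the two real polynomial equations
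$$\operatorname{Re}(P_1-yP_2)=\operatorname{Im}(P_1-yP_2)=0.$$
By Bézout's theorem there are at most $Cp^{2d}$ such points. The area formula gives
$$\tfrac12\beta\tau^4|S|\le\int_S|\operatorname{Jac}\tilde F|\,d\zeta\le Cp^{2d}\tau^2 .$$
Since $p^{2d}\le Cf^{-2d}\tau^{1/2}$, this proves (6.3). ∎

## 7. Proof of Theorem 1

By Lemma 9(b), $\rho$ is jointly measurable in $(f,z,\xi)$. For each $(f,\xi)$ the resonances form a discrete set. By Fubini, almost every $z\in\mathbb C_-$ therefore satisfies $\mathbb P(\rho=\infty)=0$ for almost every $f$. Fix such a $z$, and fix $\varepsilon>0$.

Let $I_k=[\frac1{k+1},\frac1k]$ and $\tau=e^{\varepsilon k}$. By Lemma 9(b), $1/\rho$ has Lipschitz constant $e^{o(k)}$ on $I_k$. So if $\rho\ge2\tau$ somewhere in $I_k$, then $\rho\ge\tau$ on a subinterval of $I_k$ of length at least $e^{-o(k)}/\tau$. Markov's inequality and Proposition 11 give
$$\mathbb P\big(\rho\ge2\tau\text{ somewhere in }I_k\big)\le e^{o(k)}\tau\int_{I_k}\mathbb P(\rho\ge\tau)\,df\le e^{o(k)-\varepsilon k/2}.$$
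This is summable in $k$. Apply Borel–Cantelli for a sequence $\varepsilon\downarrow0$. It shows that, almost surely, $f\log\rho\to0$ as $f\downarrow0$.

By Fubini again, almost surely this holds for almost every $z\in\mathbb C_-$. Proposition 8 now gives (1.2). ∎

## 8. Proof of Theorem 2(b)

Let $z$ range over a compact subset of $\Sigma$. We first show that $s_m(\mathcal E)\to\infty$ uniformly, for each fixed $m$.

Consider the matrix
$$M_{jk}=\int\eta_1^{j+k}A_z(0,\eta)^2\,d\eta,\qquad0\le j,k<m.$$
On solutions of (2.1), the map $\mathcal Ku=((-i\partial_{x_2})^ju(0))_{0\le j<m}$ is bounded by $C_m\|u\|_{L^2(B)}$. Extend it to $L^2(B)$ with the same norm. The matrix $\mathcal KE_z\mathcal K^T$ has entries $(-1)^kM_{jk}$, so $s_m(M)\le C_m^2s_m(E_z)$.

Uniformly in $\eta$, the Airy asymptotics give
$$A_z(0,\eta)^2=c_d\,(|\eta|^2-z)^{-1/2}e^{-\frac4{3f}(|\eta|^2-z)^{3/2}}(1+o(1)),\qquad c_d>0.$$
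Also $\operatorname{Re}[(|\eta|^2-z)^{3/2}-(-z)^{3/2}]\ge c|\eta|^2$. Rescale $\eta$ by $\sqrt f$ and use dominated convergence to get
$$e^{\frac4{3f}(-z)^{3/2}}f^{-(j+k+d-1)/2}M_{jk}\longrightarrow\frac{c_d}{\sqrt{-z}}\int\eta_1^{j+k}e^{-2\sqrt{-z}\,|\eta|^2}d\eta .$$
Up to nonzero row and column factors, the limit is the positive definite moment matrix of a real Gaussian. Hence $s_m(\mathcal E)\ge f^{C_m}e^{\Phi(z)/f}\to\infty$.

Now choose a ball $B'\Subset B$ containing the support of $V$, and suppose $\rho<\infty$. From $G=R(1+VG)$ we get
$$\|\mathcal E\psi\|_{L^2(B)}\le C\rho\big(\|\psi\|+\|\mathcal E\psi\|_{L^2(B')}\big).$$
Let $m\ge2$. In the span of the first $m$ right singular vectors of $\mathcal E$, choose a unit vector $\psi$ such that $u=\mathcal E\psi$ is orthogonal in $L^2(B')$ to the first $m-1$ Neumann eigenfunctions of $B'$. Then $\|u\|_{L^2(B)}\ge s_m(\mathcal E)$. Since $u$ solves (2.1),
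$$\|u\|_{L^2(B')}\le Cm^{-1/d}\|u\|_{H^1(B')}\le Cm^{-1/d}\|u\|_{L^2(B)}.$$
Thus $1/\rho\le C(s_m(\mathcal E)^{-1}+m^{-1/d})$, with $C$ independent of $m$. Let $f\downarrow0$ and then $m\to\infty$. ∎

**Remark (nonlocal interactions).** Both theorems remain true if one adds to $V$ a bounded operator $W=W^*=W^T$ with $W=1_{B_0}W1_{B_0}$. Here $B_0\subset B$ is a closed ball, assumed disjoint from $\overline{\mathcal Q}$ in Theorem 1. This includes finite-rank interactions like those of [HR, JY], with real compactly supported form factors.

Only the lower bound in (6.2) needs a new argument. Take $\varphi\in C_c^\infty(2B)$ equal to $1$ near $\overline B$. Then $(H_f-z)\varphi w=[-\Delta,\varphi]w$. Self-adjointness and interior regularity give $\|w\|_{L^2(B)}\le C\|w\|_{L^2(2B\setminus B)}$. Now apply (F3) in the connected set $3B\setminus B_0$.
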